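# Recognition principles for equivariant loop spaces over compact Lie groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a recognition principle for $V$-fold loop $G$-spaces for every compact Lie group $G$ and every representation $V$. Little disks are replaced by little tubes around orbits, and the equivariant Segal condition is replaced by a descent condition. We also prove nonabelian Poincaré duality for compact Lie groups, and $\Gamma$-space recognition principles for connective genuine $G$-spectra and connective global spectra.

## 1. Introduction

Let $G$ be a compact Lie group and $V$ a finite-dimensional orthogonal representation. A recognition principle identifies the structure that makes a $G$-space a $V$-fold loop space $\Omega^VX$, or the zeroth space of a genuine $G$-spectrum.

### Previous results

For finite $G$ the problem is solved. Guillou and May [GM], building on [Ha, CoW, RS], deloop algebras over the little disks operad $E_V$ when $V^G\neq0$ or the algebra is $G$-connected. Juran [J] removed these hypotheses. Stable recognition principles appear in [Sh, CoW, GM, MMO, KMZ], and a global one for finite groups in [Le]. Nonabelian Poincaré duality for finite groups is proved in [HKZ, Z].

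For groups of positive dimension, the operadic and $\Gamma$-space machines both fail, as shown by Segal and Blumberg; see the appendix of [B]. For example, take the circle group $\mathbb T$, with $V=\mathbb C$ and $Z=\mathbb T_+\wedge S^1$. The free little disks algebra on $Z$ has a single $\mathbb T$-fixed point, whereas $(\Omega^V\Sigma^VZ)^{\mathbb T}\simeq\Omega\Sigma^2Z$. Finite configurations do not see transfers along orbits of positive dimension.

The best results I know for general compact Lie groups are these.

- Caruso and Waner [CaW] approximate the fixed-point space $(\Omega^V\Sigma^VZ)^G$, in the stable case, by configurations of orbits.
- Salvatore and Wahl [SW] recognize $V$-fold loop spaces up to underlying nonequivariant equivalence. Naive $G$-spectra are treated in [GM, §2.7].
- Blumberg [B] characterizes the functors on all finite $G$-complexes that represent genuine $G$-spectra, by excision and a Wirthmüller condition involving representation spheres. He suggests that a $\Gamma$-space theory should use a domain containing all orbits.
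- Cnossen [C] characterizes the category of $G$-spectra by a universal property.

None of these is a space-level recognition principle for genuine equivariant loop spaces.

### New results

A *tube* for a subgroup $H\le G$ is a $V$-framed manifold of the form $H\times_KW$. In §2 we build a category $\mathcal T_V$ from open embeddings of tubes and restriction to subgroups. A *little tubes algebra* is a functor from $\mathcal T_V$ to spaces satisfying a Segal axiom (S), a locality axiom (L) and a descent axiom (D). No loop space or representation sphere occurs in the definition. For finite $G$ these algebras are the $E_V$-spaces.

Call a based $G$-space $X$ *$V$-connective* if $X^H$ is $(\dim V^H-1)$-connected for every closed subgroup $H$.

**Theorem A.** *For every compact Lie group $G$ and every $V$ there is an adjunction*
$$B_V:\operatorname{Fun}(\mathcal T_V,\mathcal S)\rightleftarrows\mathcal S^G_*:\Omega_V,$$
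*where $\Omega_VX$ has underlying $G$-space $\Omega^VX$, with the following properties.*

1. *If $X$ is $V$-connective, then $\Omega_VX$ is a grouplike little tubes algebra and $B_V\Omega_VX\to X$ is an equivalence.*
2. *If $A$ satisfies* (S) *and* (L), *then $B_VA$ is $V$-connective. The unit $A\to\Omega_VB_VA$ is then an equivalence if and only if $A$ satisfies* (D) *and is grouplike.*

*Thus grouplike little tubes algebras are equivalent to $V$-connective based $G$-spaces. A based $G$-space is a $V$-fold loop space if and only if it underlies such an algebra.*

**Theorem B (nonabelian Poincaré duality).** *If $X$ is $V$-connective, $H\le G$, and $M$ is a $V$-framed $H$-manifold, then*
$$\int_M(\Omega_VX)_H\longrightarrow\operatorname{Map}^H_*(M^+,X)$$
*is an equivalence. The left side is factorization homology formed with tubes.*

The stable input is simpler: tubes become orbits and embeddings become maps. This gives categories $\Gamma_G$ and $\Gamma_{\mathrm{gl}}$, defined in §6. A functor on either is *very special* if it satisfies the same three axioms and is grouplike.

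**Theorem C.** *For every compact Lie group $G$, very special $\Gamma_G$-spaces are equivalent to connective genuine $G$-spectra. Very special $\Gamma_{\mathrm{gl}}$-spaces are equivalent to connective global spectra, in Schwede's sense* [Sc], *for the family of all compact Lie groups.*

The proofs use the nonequivariant recognition principle, but no equivariant approximation theorem. We compute the fixed points of the machine, or stably its geometric fixed points, from a universal property. We then induct over subgroups.

The framed manifolds follow Horev [Ho]. The use of Weiss covers and handles follows Lurie [HA, §5.5] and Ayala–Francis [AF]. The action of a punctured representation on fixed points is central to Juran's proof for finite groups, and it reappears in §4.

**Conventions.** Subgroups are closed. They satisfy the descending chain condition, so we may induct over them. Topological categories are regarded as ∞-categories, and limits, colimits and Kan extensions are homotopical. We write $\mathcal S$ for spaces, $\mathcal O_G$ for the orbit category, and $\mathcal S^G_*\simeq\operatorname{Fun}(\mathcal O_G^{op},\mathcal S_*)$ for based $G$-spaces.

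## 2. Little tubes algebras

### 2.1 Framed manifolds and tubes

Let $H\le G$. An *$H$-manifold* means the interior of a compact smooth $H$-manifold with possibly empty boundary. Its one-point compactification $M^+$ is a finite $H$-CW complex [I]. A *$V$-framing* is an isomorphism of $H$-vector bundles $TM\cong M\times V$.

An equivariant open embedding $e:M\to N$ of $V$-framed manifolds has a derivative $de:M\to GL(V)$, equivariant for conjugation. A *framed embedding* is such an $e$ together with an $H$-homotopy $\gamma_t$ from $de$ to the constant map at the identity. Composition is
$$(e',\gamma')\circ(e,\gamma)=\big(e'e,\ (\gamma'_t\circ e)\cdot\gamma_t\big).$$
Let $\operatorname{Emb}(M,N)$ be the space of framed embeddings, with the weak $C^\infty$ topology on $e$ and the compact-open topology on $\gamma$. Inclusions of open subsets are framed by the constant homotopy.

As in any category of operators, we allow components to be discarded:
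$$\operatorname{Hom}(M,N)=\coprod_{M_0}\operatorname{Emb}(M_0,N),$$
where $M_0$ runs over the invariant open and closed subsets of $M$. This defines a topological category $\mathcal M^H$. A morphism is *total* if $M_0=M$. The morphism $M\to M_0$ given by the identity of $M_0$ is a *projection*.

A *tube* is a $V$-framed $H$-manifold diffeomorphic to $H\times_KW$, for a subgroup $K\le H$ and a $K$-representation $W$. Its *core* is the zero section $H/K$. It is *proper* if $K\ne H$. A tube that is not proper is isomorphic to $V$, by the linear map given by its framing at the origin.

Let $\mathcal D^H\subset\mathcal M^H$ be the full subcategory of finite disjoint unions of tubes. For $A:\mathcal D^H\to\mathcal S$, define factorization homology by left Kan extension:
$$\int_MA=\operatorname*{colim}_{D\in\mathcal D^H_{/M}}A(D)=\operatorname{Hom}(-,M)\otimes_{\mathcal D^H}A.$$
The total morphisms $D\to M$ form a cofinal subcategory, because their inclusion has the left adjoint $D\mapsto D_0$.

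### 2.2 The definition

The objects of $\mathcal T_V$ are pairs $(H,M)$, where $M$ is the restriction to $H$ of an object of $\mathcal D^{H'}$ for some $H\le H'\le G$. Restrictions must be included because an $H'$-orbit need not be a finite union of $H$-orbits.

The bundle $G\times_HM\to G/H$ is $V$-framed along its fibres. Its fibre $M_o$ over $o\in(G/H)^K$ is a $V$-framed $K$-manifold. A morphism $(H,M)\to(K,N)$ consists of a point $o\in(G/H)^K$ and a morphism $M_o\to N$ in $\mathcal M^K$. These data are topologized as a bundle over $(G/H)^K$.

Equivalently, a morphism pulls back along a map $G/K\to G/H$ and then applies a partial framed embedding over $G/K$. Hence $\mathcal T_V\to\mathcal O_G^{op}$ is a cocartesian fibration. Its fibre $\mathcal T^H$ over $G/H$ is a full subcategory of $\mathcal M^H$ containing $\mathcal D^H$.

For $A:\mathcal T_V\to\mathcal S$, write $A_H(M)=A(H,M)$. Each $(H,M)$ determines an $H$-space $\underline A(M)$ whose $K$-fixed points are $A_K(M)$. The *underlying $G$-space* of $A$ is $\underline A(V)$.

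**Definition 2.1.** A functor $A:\mathcal T_V\to\mathcal S$ is a *little tubes algebra* if the following hold for every $H\le G$.

- **(S)** For tubes $T_1,\dots,T_k$ with $k\geq0$, the projections give an equivalence $A_H(\coprod T_i)\to\prod A_H(T_i)$.
- **(L)** For $M\in\mathcal T^H$, the map $\int_MA_H\to A_H(M)$ is an equivalence.
- **(D)** For every proper $H$-tube $T$, restriction gives an equivalence
$$A_H(T)\longrightarrow\lim_{H/K\in\mathcal O_H^{op},\ K\ne H}A_K(T).$$

The target in (D) is $\operatorname{Map}^H(E\mathcal P,\underline A(T))$, where $\mathcal P$ is the family of proper subgroups of $H$.

Under (S), the embeddings of $\emptyset$ supply basepoints, and $A_H(V)$ is an $E_n$-space for $n=\dim V^H$. We call $A$ *grouplike* if $\pi_0A_H(V)$ is a group whenever $V^H\ne0$.

The structure is recursive. Suppose it is given on all proper subgroups of $G$. What remains is an algebra over the ordinary coloured operad of $G$-tubes, with an algebra map to $D\mapsto\lim_{K\ne G}A_K(D)$ that is an equivalence on proper tubes. The only new space to be supplied is $A_G(V)$.

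### 2.3 The machine

Pontryagin–Thom collapse makes $(H,M)\mapsto(G\times_HM)^+$ a functor $\mathcal T_V^{op}\to\mathcal S^G_*$. Define
$$(\Omega_VX)_H(M)=\operatorname{Map}_*^G((G\times_HM)^+,X)=\operatorname{Map}_*^H(M^+,X).$$
The left adjoint of $\Omega_V$ is the homotopy coend, or two-sided bar construction,
$$B_VA=\int^{(H,M)\in\mathcal T_V}(G\times_HM)^+\wedge A_H(M)_+.$$

For every $X$, the functor $\Omega_VX$ satisfies (S) and is grouplike. It also satisfies (D): a proper tube $T$ has no $H$-fixed point, so $E\mathcal P_+\wedge T^+\to T^+$ is an $H$-equivalence.

### 2.4 Finite groups and the circle

This subsection is not used in the proofs.

**Proposition 2.2.** *If $G$ is finite, then* (L) *is vacuous. Given* (S), *axiom* (D) *is equivalent to the equivariant Segal condition: for all $K\le H\le G$, the composite*
$$A_H(H\times_KV)\to A_K(H\times_KV)\to A_K(V)$$
*of restriction and projection is an equivalence.*

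*Proof.* Every tube is isomorphic to some $H\times_KV$, and its restrictions are unions of tubes. So $\mathcal T^H=\mathcal D^H$.

The displayed composite is the map on $H$-fixed points of $\underline A(H\times_KV)\to\operatorname{Coind}_K^H\underline A(V)$. Assume inductively that both conditions hold for proper subgroups of $H$. By (S) and the double coset decomposition, this map is an equivalence on the fixed points of every proper subgroup. For $K\ne H$, its target $Y$ satisfies $Y^H\simeq\operatorname{Map}^H(E\mathcal P,Y)$. So it is an equivalence on $H$-fixed points exactly when (D) holds for $H\times_KV$. ∎

Thus for finite $G$ our algebras are $E_V$-spaces in Segal's form, and Theorem A specializes to the theorem of Guillou–May and Juran.

For $G=\mathbb T$, let $A$ be a grouplike algebra with underlying $\mathbb T$-space $Y$, and let $T\subset V$ be a tube around a free orbit. Then $A_e(T)$ is the free loop space of $BY^e$, and $A_{\mathbb T}(T)\simeq BY^e$. The inclusion $T\subset V$ gives a map $BY^e\to Y^{\mathbb T}$. This is the dimension-shifting transfer that little disks miss.

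## 3. Nonabelian Poincaré duality

Fix $H\le G$. Let $\Lambda$ be the poset of nonempty finite subsets of $(0,1)$, with an arrow $\sigma\to\tau$ when $\sigma\supseteq\tau$.

For $D\in\mathcal D^H$ and an invariant open set $U\subset M$, let $\operatorname{Emb}(D,M;U)\subset\operatorname{Emb}(D,M)$ be the open subspace of embeddings that carry all cores into $U$.

**Lemma 3.1.**

1. *The inclusion $\operatorname{Emb}(D,U)\to\operatorname{Emb}(D,M;U)$ is a weak equivalence.*
2. *Evaluation at the origins is a weak equivalence from $\operatorname{Emb}(\coprod_mV,\coprod_kV)$ to the space of ordered configurations of $m$ points in $\coprod_kV^H$.*

*Proof.* On each tube put
$$s_\lambda[h,w]=\big[h,\ w/\sqrt{1+\lambda^2|w|^2}\,\big],\qquad\lambda\ge0,$$
framed by $t\mapsto ds_{(1-t)\lambda}$. Then $s_0$ is the identity, and the image of $s_\lambda$ has radius $1/\lambda$. Precomposition with $s_\lambda$ preserves both spaces in (1). For large $\lambda$ it carries any given compact subset of the larger space into the smaller. This proves (1).

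For (2), first ignore framings. After shrinking, a compact family of equivariant embeddings is joined to its affine approximations at the origins by straight-line isotopies. So taking 1-jets identifies the unframed embedding space, up to weak equivalence, with the product of the configuration space and $(GL(V)^H)^m$. Since $V$ is equivariantly contractible, the framed embedding space is the homotopy fibre of the projection to the second factor. ∎

In particular, every framed embedding between non-proper tubes is an equivalence in $\mathcal D^H$.

**Lemma 3.2.** *If $A:\mathcal D^H\to\mathcal S$ satisfies* (S), *the projections give an equivalence $\int_{M\sqcup N}A\to\int_MA\times\int_NA$.*

*Proof.* A tube has connected orbit space, so it embeds wholly in $M$ or wholly in $N$. The category of total morphisms into $M\sqcup N$ is therefore the product of those for $M$ and $N$. Now use (S) and the fact that products of spaces preserve colimits in each variable. ∎

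A *collar* in a locally compact Hausdorff $H$-space $Q$ is an invariant open subset $N\times(0,1)$ such that:

- $N$ is an $H$-manifold and $N\times(0,1)$ admits a $V$-framing;
- $N\times[a,b]$ is closed in $Q$ for all $0<a\le b<1$.

For $\sigma\in\Lambda$, put $Q_\sigma=Q\setminus(N\times\sigma)$.

**Lemma 3.3.** *If $X$ is $V$-connective, then for any collar the map*
$$\operatorname*{colim}_{\sigma\in\Lambda}\operatorname{Map}_*^H(Q_\sigma^+,X)\to\operatorname{Map}_*^H(Q^+,X)$$
*is an equivalence.*

*Proof.* Apart from the basepoint, a cell $H/K\times D^j$ of $N^+$ has $j\le\dim N^K=\dim V^K-1$. For such $j$ we have $\pi_jX^K=0$. By obstruction theory, $F=\operatorname{Map}_*^H(N^+,X)$ is connected.

The collar makes $(N\times\sigma)^+\to Q^+$ a based $H$-cofibration with quotient $Q_\sigma^+$. So there is a fibre sequence
$$\operatorname{Map}_*^H(Q_\sigma^+,X)\to\operatorname{Map}_*^H(Q^+,X)\to\prod_{t\in\sigma}F.$$
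The homotopy fibre of the first map over $f$ is $\prod_{t\in\sigma}\Pi_t$, where $\Pi_t$ is the space of paths in $F$ from $f|_{N\times\{t\}}$ to the constant map. Each $\Pi_t$ is nonempty, and arrows of $\Lambda$ act by projections.

Colimits of spaces commute with pullback. So the homotopy fibre of the map in the lemma is $\operatorname{colim}_\sigma\prod_{t\in\sigma}\Pi_t$. This is the join of infinitely many nonempty spaces, which is weakly contractible. ∎

**Proof of Theorem B.** Put $A=(\Omega_VX)_H$. Call an $H$-manifold *good* if the theorem holds for each of its $V$-framings. Tubes are good by definition, and finite disjoint unions of good manifolds are good by Lemma 3.2.

*Step 1: cutting.* Suppose that $M$ has a collar, and that $N\times(0,1)$ and $M_{\{1/2\}}$ are good. We show that $M$ is good.

Each $M_\sigma$ is diffeomorphic to the disjoint union of $M_{\{1/2\}}$ and $|\sigma|-1$ copies of $N\times(0,1)$. So it is good.

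For $D\in\mathcal D^H$, the open sets $\operatorname{Emb}(D,M;M_{\{t\}})$ cover $\operatorname{Emb}(D,M)$. Indeed, there are finitely many cores, and each is an orbit and so meets at most one $N\times\{t\}$. The finite intersections of this cover are the spaces $\operatorname{Emb}(D,M;M_\sigma)$.

A space is the homotopy colimit of the finite intersections of any open cover [HA, Theorem A.3.1]. By Lemma 3.1(1), and after summing over domains of definition,
$$\operatorname*{colim}_\sigma\operatorname{Hom}(D,M_\sigma)\simeq\operatorname{Hom}(D,M).$$
Tensoring with $A$ gives $\operatorname{colim}_\sigma\int_{M_\sigma}A\simeq\int_MA$. By Lemma 3.3, $M$ is good.

*Step 2: handles.* We prove that $E|_{\operatorname{int}P}$ is good for every $H$-vector bundle $E$ over a compact smooth $H$-manifold $P$ with boundary. The theorem is the case of the zero bundle.

By equivariant Morse theory [W, §4], $P$ is built by attaching finitely many handles $H\times_K(D(W_1)\times D(W_2))$ along $H\times_K(S(W_1)\times D(W_2))$. Induct first on $\dim P$ and then on the number of handles. The empty manifold is good.

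Let $P$ be obtained from $P'$ by attaching one handle. If $W_1=0$, this adds a disjoint tube. Otherwise cut $E|_{\operatorname{int}P}$ along
$$N=E\big|_{H\times_K(\frac12S(W_1)\times\operatorname{int}D(W_2))},$$
using the radial collar. The complement of $N$ is the disjoint union of a tube and a manifold diffeomorphic to $E|_{\operatorname{int}P'}$, so it is good. The collar is diffeomorphic to the total space of a vector bundle over the closed manifold $H\times_KS(W_1)$. That manifold has dimension less than $\dim P$, so the collar is good. Step 1 completes the induction. ∎

In particular, $\Omega_VX$ satisfies (L) when $X$ is $V$-connective.

## 4. Geometric fixed points of an algebra

Keep $H$ fixed. Write $V=\mathbb R^n\oplus V'$, where $\mathbb R^n=V^H$, and let $r:V\to[0,\infty)$ be the distance from $V^H$.

Let $\mathcal D_n$ be the category of §2.1 for the trivial group and the representation $\mathbb R^n$. It is the category of operators of the $E_n$-operad, so functors $\mathcal D_n\to\mathcal S$ satisfying (S) are $E_n$-spaces [HA, Proposition 2.4.2.5]. Put $(\Omega_nZ)(R)=\operatorname{Map}_*(R^+,Z)$. We use the classical recognition principle in this form.

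**Theorem 4.1** (Boardman–Vogt, May, Segal; see [HA, Theorem 5.2.6.10]). *The left adjoint $B_n$ of $\Omega_n:\mathcal S_*\to\operatorname{Fun}(\mathcal D_n,\mathcal S)$ takes values in $(n-1)$-connected spaces. If $C$ is a grouplike $E_n$-space, then $C\to\Omega_nB_nC$ is an equivalence.*

An $E_0$-space is a based space, and we count it as grouplike.

Taking $H$-fixed points gives a functor $\varphi:\mathcal D^H\to\mathcal D_n$. It has the section $j(R)=R\times V'$. For $A:\mathcal D^H\to\mathcal S$, let $A^\varphi$ be the left Kan extension of $A$ along $\varphi$:
$$A^\varphi(R)=\operatorname{Hom}((-)^H,R)\otimes_{\mathcal D^H}A.$$

To compute it, define for $\sigma\in\Lambda$
$$U_\sigma=\{v\in V: r(v)<\max\sigma,\ r(v)\notin\sigma\}.$$
For $\sigma\supseteq\tau$, let $U_\sigma\to U_\tau$ discard the part where $r>\max\tau$ and include the rest. This is a functor $\Lambda\to\mathcal M^H$. On $H$-fixed points it is constant at $\mathbb R^n$.

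**Lemma 4.2.** *For $D\in\mathcal D^H$ and $k\ge0$, taking fixed points gives an equivalence*
$$\operatorname*{colim}_{(\sigma_i)\in\Lambda^k}\operatorname{Hom}\Big(D,\coprod_{i=1}^kU_{\sigma_i}\Big)\to\operatorname{Hom}\Big(D^H,\coprod_k\mathbb R^n\Big).$$

*Proof.* We write the proof for $k=1$. In general one replaces $V$ by $\coprod_kV$ and performs each operation on $\Lambda$ in all coordinates.

Put $E(\sigma)=\coprod_{D_0}\operatorname{Emb}(D_0,V;U_\sigma)$. Let an arrow $\sigma\to\tau$ discard the tubes whose cores have $r>\max\tau$. The set of discarded tubes is locally constant, so this is continuous. By Lemma 3.1(1), $\operatorname{Hom}(D,U_\sigma)\to E(\sigma)$ is a natural weak equivalence over $\operatorname{Hom}(D^H,\mathbb R^n)$.

Equivariant embeddings preserve isotropy groups. So cores of proper tubes land where $r>0$, and the other cores land where $r=0$.

For $0<\varepsilon<1$, let $E^\varepsilon(\sigma)\subset E(\sigma)$ be the open subspace where all proper cores have $r>\varepsilon$. Let $\Lambda_\varepsilon\subset\Lambda$ consist of the subsets of $[\varepsilon,1)$. Every compact subset of $E(\sigma)$ lies in some $E^\varepsilon(\sigma)$, so
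$$\operatorname*{colim}_\Lambda E\simeq\operatorname*{colim}_{\varepsilon\to0}\ \operatorname*{colim}_{\Lambda_\varepsilon}E^\varepsilon.$$

For $\sigma\in\Lambda_\varepsilon$, the map $E^\varepsilon(\sigma\cup\{\varepsilon\})\to E^\varepsilon(\sigma)$ is a homeomorphism. The functor $\sigma\mapsto\sigma\cup\{\varepsilon\}$, from $\Lambda_\varepsilon$ to its subposet of sets containing $\varepsilon$, is a right adjoint and hence cofinal. That subposet has the terminal object $\{\varepsilon\}$. Therefore
$$\operatorname*{colim}_{\Lambda_\varepsilon}E^\varepsilon\simeq E^\varepsilon(\{\varepsilon\}).$$

The right side is the union of the spaces $\operatorname{Emb}(D_0,V)$ for which $D_0$ contains no proper tube. By Lemma 3.1(2) and its nonequivariant case, it maps to $\operatorname{Hom}(D^H,\mathbb R^n)$ by an equivalence. This holds for every $\varepsilon$, which proves the lemma. ∎

**Proposition 4.3.** *Let $A:\mathcal D^H\to\mathcal S$ satisfy* (S).

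1. *There is a natural equivalence $A^\varphi(\mathbb R^n)\simeq\operatorname{colim}_\sigma\int_{U_\sigma}A$.*
2. *$A^\varphi$ is an $E_n$-space. It is grouplike if the $E_n$-space $A\circ j$ is.*
3. *If $X$ is $V$-connective, restriction to fixed points induces an equivalence $(\Omega_VX)_H^\varphi\to\Omega_n(X^H)$.*

*Proof.* Tensor Lemma 4.2 with $A$ and apply Lemma 3.2. This gives
$$A^\varphi\Big(\coprod_k\mathbb R^n\Big)\simeq\prod_{i=1}^k\operatorname*{colim}_{\sigma_i}\int_{U_{\sigma_i}}A,$$
compatibly with projections. So (1) holds, and $A^\varphi$ satisfies (S).

Every $\sigma$ maps to a singleton $\{s\}$, and the map $\int_{U_{\{s\}}}A\to A^\varphi(\mathbb R^n)$ factors through $A(V)$. Hence the map of $E_n$-spaces $A\circ j\to A^\varphi$ is surjective on $\pi_0$. A quotient monoid of a group is a group, which gives (2).

For (3), apply Lemma 3.3 to $Q=\{r\le1\}$ with the collar $\{0<r<1\}$. We have
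$$Q_\sigma=U_\sigma\sqcup\{\max\sigma<r\le1\}.$$
The one-point compactification of the second summand is a reduced cone, so it is $H$-contractible. Also $Q^+$ deformation retracts equivariantly onto $(V^H)^+$. By (1) and Theorem B,
$$(\Omega_VX)_H^\varphi(\mathbb R^n)\simeq\operatorname*{colim}_\sigma\operatorname{Map}_*^H(U_\sigma^+,X)\simeq\operatorname{Map}_*^H(Q^+,X)\simeq\Omega^n(X^H).$$
All these equivalences commute with restriction to $(V^H)^+$. Both functors in (3) satisfy (S), so this proves (3). ∎

We next recover $A(V)$ from $A^\varphi$ and the values of $A$ on proper tubes. For $0<a<b<1$, put
$$A\langle a\rangle=\int_{\{r<a\}}A,\qquad A\langle a,b\rangle=\int_{\{a<r<b\}}A.$$
Lemma 3.2 and the inclusions of open sets give products
$$A\langle a\rangle\times A\langle a,b\rangle\to A\langle b\rangle,\qquad A\langle a,b\rangle\times A\langle b,c\rangle\to A\langle a,c\rangle,$$
which are associative up to homotopy.

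Say that $A$ has *invertible shells* if, for all $a<b<c$ and $y\in A\langle a,b\rangle$, there is $z\in A\langle b,c\rangle$ with $yz$ in the component of the basepoint.

This holds for $(\Omega_VX)_H$ when $X$ is $V$-connective. Indeed, by Theorem B, $A\langle a,b\rangle$ is then the space of loops in $\operatorname{Map}_*^H((\mathbb R^n\times S(V'))^+,X)$ parametrized by $[a,b]$, and the product is concatenation.

**Proposition 4.4.** *Let $f:A\to A'$ be a map of functors $\mathcal D^H\to\mathcal S$ satisfying* (S). *Suppose that $f$ is an equivalence on proper tubes, that $f^\varphi$ is an equivalence, and that $A'$ has invertible shells. Then $f$ is an equivalence.*

*Proof.* Only proper tubes embed in a manifold $M$ with $M^H=\emptyset$. So $\int_Mf$ is an equivalence for every such $M$. In particular, $A$ also has invertible shells.

We claim that multiplication by any $y\in A\langle a,b\rangle$ is an equivalence $A\langle a\rangle\to A\langle b\rangle$. Multiplication by the basepoint is an equivalence, since it is induced by an inclusion of non-proper tubes. Choose $z$ and then $w$ so that $yz$ and $zw$ lie in basepoint components. Multiplication by $z$ then has both a right and a left homotopy inverse. It is therefore an equivalence, and so is multiplication by $y$.

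Put $N_\sigma=U_\sigma\cap\{r>\min\sigma\}$. These manifolds form a diagram on $\Lambda$, by discarding and including as before. The projections $U_\sigma\to N_\sigma$ are natural. By Lemma 3.2, the map
$$\int_{U_\sigma}A\longrightarrow\int_{N_\sigma}A$$
is a product projection with fibre $A\langle\min\sigma\rangle$.

For $\sigma\to\tau$, the induced map of fibres is the identity if $\min\sigma=\min\tau$. Otherwise it is multiplication by an element of $A\langle\min\sigma,\min\tau\rangle$. By the claim, all naturality squares are cartesian.

For a cartesian natural transformation of diagrams of spaces, each component is a pullback of the map on colimits [HTT, Theorem 6.1.3.9]. Apply this at $\sigma=\{1/2\}$, where $N_\sigma=\emptyset$. With Proposition 4.3(1), we obtain a fibre sequence
$$A(V)\longrightarrow A^\varphi(\mathbb R^n)\longrightarrow\operatorname*{colim}_\sigma\int_{N_\sigma}A.$$

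There is such a sequence for $A'$ too, and $f$ maps one to the other. It is an equivalence on the middle terms by hypothesis, and on the right terms because $N_\sigma^H=\emptyset$. So it is an equivalence at $V$. It is now an equivalence on all tubes, and (S) finishes the proof. ∎

## 5. Proof of Theorem A

We use a general formula. Let $p:\mathcal C\to\mathcal I^{op}$ be a cocartesian fibration, and let $i$ be the inclusion of the fibre over $x$. Right Kan extension along $i$ is given by
$$(i_*F)(c)\simeq\lim_{\alpha\in\mathcal I(x,\,pc)}F(\alpha^*c).\tag{5.1}$$
Indeed, the comma category $c\downarrow i$ lies over the space $\mathcal I(x,pc)$. Its fibre over $\alpha$ has the cocartesian arrow $c\to\alpha^*c$ as an initial object.

**Proposition 5.1.** *Let $A:\mathcal T_V\to\mathcal S$ satisfy* (L), *and put $X=B_VA$. For $H\le G$ and $n=\dim V^H$, the composite*
$$A_H^\varphi\to(\Omega_VX)_H^\varphi\to\Omega_n(X^H)\tag{5.2}$$
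*is adjoint to an equivalence $B_n(A_H^\varphi)\simeq X^H$. In particular, $X$ is $V$-connective.*

*Proof.* The functor $(-)^H:\mathcal S_*^G\to\mathcal S_*$ preserves colimits. Let $\rho$ be its right adjoint. For a based space $Z$, define $F_Z$ on $\mathcal T^H$ by
$$F_Z(M)=\operatorname{Map}_*((M^H)^+,Z).$$
Restriction to fixed points and the counit of $\rho$ give a map $(\Omega_V\rho Z)_H\to F_Z$. Hence they give a map $\Omega_V\rho Z\to i_*F_Z$, where $i:\mathcal T^H\to\mathcal T_V$ is the inclusion. By (5.1), its value at $(K,M)$ is
$$\operatorname{Map}_*\big(((G\times_KM)^H)^+,Z\big)\to\lim_{o\in(G/K)^H}\operatorname{Map}_*((M_o^H)^+,Z).$$

The projection $(G\times_KM)^H\to(G/K)^H$ is a fibre bundle over a compact manifold, with fibres $M_o^H$. So the one-point compactification of its total space is the colimit, in based spaces, of the $(M_o^H)^+$. The displayed map is therefore an equivalence.

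We obtain equivalences, natural in $Z$,
$$\begin{aligned}\operatorname{Map}_*(X^H,Z)&\simeq\operatorname{Nat}_{\mathcal T_V}(A,\Omega_V\rho Z)\simeq\operatorname{Nat}_{\mathcal T^H}(A_H,F_Z)\\&\simeq\operatorname{Nat}_{\mathcal D^H}(A_H,(\Omega_nZ)\circ\varphi)\simeq\operatorname{Nat}_{\mathcal D_n}(A_H^\varphi,\Omega_nZ).\end{aligned}$$
The third holds because (L) says that $A_H$ is left Kan extended from $\mathcal D^H$. By construction, the identity of $X^H$ corresponds to (5.2). The Yoneda lemma gives the equivalence, and Theorem 4.1 gives the connectivity. ∎

**Proof of Theorem A(2).** Connectivity is Proposition 5.1. The "only if" direction holds because every $\Omega_VX$ is grouplike and satisfies (D).

Conversely, let $A$ be a grouplike algebra. Put $X=B_VA$ and $A'=\Omega_VX$, and let $\eta:A\to A'$ be the unit. Since $X$ is $V$-connective, $A'$ is an algebra by §2.3 and Theorem B. We prove by induction on $H$ that $\eta_H$ is an equivalence on all of $\mathcal T^H$.

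On a proper $H$-tube, $\eta_H$ is an equivalence by the inductive hypothesis and axiom (D) for $A$ and $A'$.

The $E_n$-space $A_H^\varphi$ is grouplike by Proposition 4.3(2). So the composite (5.2) is an equivalence, by Proposition 5.1 and Theorem 4.1. Its second map is an equivalence by Proposition 4.3(3). Hence $\eta_H^\varphi$ is an equivalence.

The functor $A'_H$ has invertible shells. By Proposition 4.4, $\eta_H$ is an equivalence on $\mathcal D^H$. By (L), it is an equivalence on $\mathcal T^H$. This completes the induction. ∎

**Proof of the rest of Theorem A.** Let $X$ be $V$-connective. We have seen that $\Omega_VX$ is a grouplike algebra. By part (2) and the triangle identity, $\Omega_V$ carries the counit $\epsilon:B_V\Omega_VX\to X$ to an equivalence.

The source and target of $\epsilon$ are $V$-connective. By Proposition 4.3(3), $\Omega^n(\epsilon^H)$ is an equivalence for $n=\dim V^H$. Since $\epsilon^H$ is a map of $(n-1)$-connected spaces, it is an equivalence. This proves (1) and the equivalence of categories.

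It remains to see that every $\Omega^VX$ has a $V$-connective delooping. The $V$-connective $G$-spaces form an accessible subcategory closed under colimits, so their inclusion has a right adjoint $\tau$. Each $G/H_+\wedge S^V$ is $V$-connective. Hence $\Omega^V\tau X\to\Omega^VX$ is an equivalence. ∎

It follows formally that, for any little tubes algebra $A$, the unit $A\to\Omega_VB_VA$ is the initial map to a grouplike algebra.

Letting $V$ vary gives the operadic form of the stable recognition principle. For $V\subset W$, product with the orthogonal complement $W-V$ defines a functor $\mathcal T_V\to\mathcal T_W$.

**Corollary 5.2.** *Connective genuine $G$-spectra are equivalent to compatible systems of grouplike little tubes algebras, indexed by the finite-dimensional subrepresentations of a complete $G$-universe.*

*Proof.* Genuine $G$-spectra form the limit of the categories $\mathcal S_*^G$ along the functors $\Omega^{W-V}$. A $G$-spectrum $E$ is connective if and only if every $\Omega^\infty\Sigma^VE$ is $V$-connective. For one direction, smashing with $S^{V-V^H}$ preserves connective $H$-spectra. For the other, take $V$ trivial.

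Cellular obstruction theory shows that $\Omega^{W-V}$ takes $W$-connective spaces to $V$-connective spaces. The restriction of $\Omega_WX$ to $\mathcal T_V$ is $\Omega_V(\Omega^{W-V}X)$. Now take the limit of the equivalences of Theorem A. ∎

## 6. Γ-spaces and global spectra

### 6.1 Definitions

We treat both cases of Theorem C together. Let $\mathcal I$ be either $\mathcal O_G$ or the global indexing category $\mathrm{Glo}$. The objects of $\mathrm{Glo}$ are the compact Lie groups, and $\mathrm{Glo}(K,H)=\hom(K,H)_{hH}$. We denote the object $G/H$ of $\mathcal O_G$ by $H$, and we call all morphisms of $\mathcal O_G$ injective.

In both cases, for $L\le H$,
$$\text{the fibre of }\mathcal I(K,L)\to\mathcal I(K,H)\text{ over }\alpha\text{ is }(\alpha^*(H/L))^K.\tag{6.1}$$
For $\mathcal O_G$ this is immediate. For $\mathrm{Glo}$, take homotopy $H$-orbits of the bundle $H\times_L\hom(K,L)\to\hom(K,H)$. It is a bundle because $\hom(K,H)$ is a topological disjoint union of $H$-orbits.

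Based $H$-spaces and genuine $H$-spectra form diagrams of symmetric monoidal categories on $\mathcal I^{op}$, and $\Sigma^\infty$ is natural. A *lax section* consists of $H$-spectra $E_H$ and coherent maps $\alpha^*E_H\to E_K$ for $\alpha\in\mathcal I(K,H)$. Let $\mathrm{Sp}^{\mathcal I}$ consist of the lax sections for which these maps are equivalences when $\alpha$ is injective.

For $\mathcal I=\mathcal O_G$ this is the category of $G$-spectra, since $G/G$ is terminal. For $\mathcal I=\mathrm{Glo}$ it is the category of global spectra, by the main theorem of Linskens, Nardin and Pol [LNP]. It is presentable, with limits and colimits computed componentwise. An object $E$ is connective if each $E_H$ is.

Let $\mathcal F^H\subset\mathcal S_*^H$ be the full subcategory on the $D_+$, where $D$ is a finite disjoint union of $H$-orbits. Let $\Gamma_{\mathcal I}\to\mathcal I^{op}$ be the cocartesian fibration whose fibre over $H$ is the full subcategory of $\mathcal S_*^H$ on the objects $\alpha^*D_+$, for $\alpha\in\mathcal I(H,H')$ and $D_+\in\mathcal F^{H'}$. A morphism $(H,M)\to(K,N)$ is thus an element $\alpha\in\mathcal I(K,H)$ and a based $K$-map $\alpha^*M_+\to N_+$.

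These are the categories $\Gamma_G$ and $\Gamma_{\mathrm{gl}}$. For trivial $G$, the category $\Gamma_G$ is that of finite based sets, as in [Se].

**Definition 6.1.** A functor $A:\Gamma_{\mathcal I}\to\mathcal S$ is *very special* if, for every $H$, the monoid $\pi_0A_H(H/H)$ is a group and the following hold.

- **(S)** $A_H$ takes finite disjoint unions of orbits to products.
- **(L)** $A_H$ is left Kan extended from $\mathcal F^H$.
- **(D)** For $J\ne H$, the map $A_H(H/J)\to\lim_{H/K,\ K\ne H}A_K(H/J)$ is an equivalence.

Define $\Omega_\infty:\mathrm{Sp}^{\mathcal I}\to\operatorname{Fun}(\Gamma_{\mathcal I},\mathcal S)$ by
$$(\Omega_\infty E)_H(M)=\Omega^\infty(M_+\wedge E_H)^H.$$
It preserves filtered colimits. It preserves limits because each $\Sigma^\infty M_+$ is dualizable. So it has a left adjoint $B_\infty$. We prove that this adjunction restricts to the equivalences of Theorem C.

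### 6.2 Standard facts

The category $\mathcal F^H$ is the cocartesian operad on $\mathcal O_H$. So functors on $\mathcal F^H$ satisfying (S) are the same as functors from $\mathcal O_H$ to $E_\infty$-spaces [HA, Theorem 2.4.3.18]. If $A$ satisfies (S), the classical infinite loop space machine turns $A_H$ into a functor $a_H$ from $\mathcal O_H$ to connective spectra.

For any $a:\mathcal O_H\to\mathrm{Sp}$, put
$$\operatorname{cof}(a)=\operatorname{cofib}\Big(\operatorname*{colim}_{H/J,\ J\ne H}a(H/J)\to a(H/H)\Big).$$
For $E\in\mathrm{Sp}^{\mathcal I}$, put $e_H(M)=(M_+\wedge E_H)^H$. This functor of $H$-spaces $M$ preserves colimits.

We use the following facts from [LMS, Chapter II].

- The geometric fixed points are $\Phi^HE_H=\operatorname{cof}(e_H)$. The functor $\Phi^H$ is symmetric monoidal, preserves colimits, and takes $\Sigma^\infty M_+$ to $\Sigma^\infty M^H_+$. Geometric fixed points jointly detect equivalences.
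- The Wirthmüller isomorphism identifies $H/J_+\wedge E_H$ with $\operatorname{Coind}_J^H(S^{T}\wedge E_J)$, where $T$ is the tangent representation of $H/J$ at the identity coset.

By induction on $H$, the second fact shows that $e_H(M)$ is connective for every $M$ when $E$ is connective. The same induction, with the first fact, shows that $E$ is connective when all $\Phi^HE_H$ are.

### 6.3 Proof of Theorem C

**Lemma 6.2.** *If $E$ is connective, then $\Omega_\infty E$ is very special.*

*Proof.* Axiom (S) and the group condition are clear. By the Wirthmüller isomorphism, the $H$-space $\Omega^\infty(H/J_+\wedge E_H)$ is coinduced from $J$. For $J\ne H$ the space $E\mathcal P$ is $J$-contractible, which gives (D).

For (L), the unbased maps $D\to M$ from finite unions of orbits are cofinal in $\mathcal F^H_{/M_+}$, as in §2.1. They form a category with finite coproducts, which is therefore sifted, and the colimit of the $D$ is $M$. Now $e_H$ preserves colimits and has connective values, and $\Omega^\infty$ preserves sifted colimits of connective spectra. ∎

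**Proposition 6.3.** *Let $A$ satisfy* (S) *and* (L), *and put $E=B_\infty A$. For every $K$, the map $a_K\to e_K$ given by the unit induces an equivalence*
$$\operatorname{cof}(a_K)\to\Phi^KE_K.$$
*In particular, $E$ is connective.*

*Proof.* On the category of all lax sections, evaluation at $K$ has the right adjoint
$$Y\longmapsto\Big(\lim_{\alpha\in\mathcal I(K,H)}\alpha_*Y\Big)_H,$$
where $\alpha_*$ is right adjoint to $\alpha^*$. This is the formula for relative right Kan extension [HTT, §4.3.2]. So the functor $E'\mapsto\Phi^KE'_K$ on lax sections has a right adjoint $\rho$. For an $H$-spectrum $Y$ and a spectrum $Z$,
$$\operatorname{Map}(Y,(\rho Z)_H)\simeq\operatorname{Map}(c_H(Y),Z),\qquad c_H(Y)=\operatorname*{colim}_{\alpha\in\mathcal I(K,H)}\Phi^K\alpha^*Y.\tag{6.2}$$

We claim that $\rho Z$ lies in $\mathrm{Sp}^{\mathcal I}$. By (6.2), it suffices to show that $c_J(Y)\to c_H(H_+\wedge_JY)$ is an equivalence for $J\le H$ and every $J$-spectrum $Y$. Both sides preserve colimits, so we may take $Y=\Sigma^\infty J/L_+$. Consider
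$$\Sigma^\infty\mathcal I(K,L)_+=c_L(\mathbb S)\to c_J(\Sigma^\infty J/L_+)\to c_H(\Sigma^\infty H/L_+).$$
By (6.1), the first map and the composite are equivalences. Hence so is the second map, which proves the claim.

On the fibre of $\Gamma_{\mathcal I}$ over $K$, put $F_Z(N)=\Omega^\infty(N^K_+\wedge Z)$. Passage to geometric fixed points and the counit of $\rho$ give a map $(\Omega_\infty\rho Z)_K\to F_Z$, and hence a map $\Omega_\infty\rho Z\to i_*F_Z$. Taking $Y$ in (6.2) to be the dual of $\Sigma^\infty M_+$ gives
$$(\Omega_\infty\rho Z)_H(M)\simeq\lim_{\alpha\in\mathcal I(K,H)}\Omega^\infty\big((\alpha^*M)^K_+\wedge Z\big).$$
By (5.1), this says that $\Omega_\infty\rho Z\to i_*F_Z$ is an equivalence.

Let $\delta Z:\mathcal O_K\to\mathrm{Sp}$ have value $Z$ at $K/K$ and zero elsewhere. Using (L) and then (S), we obtain
$$\begin{aligned}\operatorname{Map}(\Phi^KE_K,Z)&\simeq\operatorname{Nat}(A,\Omega_\infty\rho Z)\simeq\operatorname{Nat}_{\mathcal F^K}(A_K,F_Z)\\&\simeq\operatorname{Nat}_{\mathcal O_K}(a_K,\delta Z)\simeq\operatorname{Map}(\operatorname{cof}(a_K),Z).\end{aligned}$$
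The last step holds because $\mathcal O_K$ is obtained from its subcategory of proper orbits by adjoining a terminal object. The identity of $\Phi^KE_K$ corresponds to the map in the statement, so that map is an equivalence by the Yoneda lemma.

Each $\operatorname{cof}(a_K)$ is connective, so $E$ is connective. ∎

**Proof of Theorem C.** Let $A$ be very special and put $E=B_\infty A$. By Proposition 6.3 and Lemma 6.2, $E$ is connective and $\Omega_\infty E$ is very special. We show by induction on $H$ that the unit $\eta_H:A_H\to(\Omega_\infty E)_H$ is an equivalence.

By (D) and the inductive hypothesis, $\eta_H$ is an equivalence on proper orbits. Since $e_H$ has connective values, $a_H\to e_H$ is also an equivalence on proper orbits. It is an equivalence on $\operatorname{cof}$ by Proposition 6.3, and hence it is an equivalence at $H/H$.

Since $A_H(H/H)$ is grouplike, it is equivalent to $\Omega^\infty a_H(H/H)$. So $\eta_H$ is an equivalence on all orbits. Axioms (S) and (L) complete the induction.

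Finally, $\Omega_\infty$ detects equivalences between connective objects, as one sees by evaluating at the objects $(H,H/H)$. By Lemma 6.2 and the triangle identity, the counit is an equivalence on connective objects. ∎

### 6.4 Group completion

The machine also accepts input that is not grouplike. Suppose that $A$ satisfies (S) and (L). The argument of Lemma 3.2 shows that the fold maps make each $A_H(M)$ an $E_\infty$-space, naturally in $(H,M)$. Let $A^{gp}$ be the objectwise group completion.

**Corollary 6.4.** *The unit $A\to\Omega_\infty B_\infty A$ is an objectwise group completion if and only if $A^{gp}$ satisfies* (D).

*Proof.* Group completion preserves finite products and sifted colimits, so $A^{gp}$ satisfies (S) and (L). It has the same functors $a_K$ as $A$. By Proposition 6.3, $B_\infty A\to B_\infty A^{gp}$ is an equivalence. By Theorem C and Lemma 6.2, the unit of $A^{gp}$ is an equivalence exactly when $A^{gp}$ satisfies (D). ∎

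## References

[AF] D. Ayala and J. Francis, *Factorization homology of topological manifolds*, J. Topol. 8 (2015).

[B] A. J. Blumberg, *Continuous functors as a model for the equivariant stable homotopy category*, Algebr. Geom. Topol. 6 (2006), 2257–2295.

[C] B. Cnossen, *Twisted ambidexterity in equivariant homotopy theory*, arXiv:2303.00736.

[CaW] J. Caruso and S. Waner, *An approximation theorem for equivariant loop spaces in the compact Lie case*, Pacific J. Math. 117 (1985).

[CoW] S. R. Costenoble and S. Waner, *Fixed set systems of equivariant infinite loop spaces*, Trans. Amer. Math. Soc. 326 (1991), 485–505.

[GM] B. J. Guillou and J. P. May, *Equivariant iterated loop space theory and permutative G-categories*, Algebr. Geom. Topol. 17 (2017), 3259–3339.

[Ha] H. Hauschild, *Äquivariante Konfigurationsräume und Abbildungsräume*, in Lecture Notes in Math. 788, Springer, 1980.

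[HA] J. Lurie, *Higher Algebra*, 2017.

[HKZ] A. Horev, I. Klang and F. Zou, *Equivariant nonabelian Poincaré duality and equivariant factorization homology of Thom spectra*, arXiv:2006.13348.

[Ho] A. Horev, *Genuine equivariant factorization homology*, arXiv:1910.07226.

[HTT] J. Lurie, *Higher Topos Theory*, Ann. of Math. Stud. 170, 2009.

[I] S. Illman, *The equivariant triangulation theorem for actions of compact Lie groups*, Math. Ann. 262 (1983).

[J] B. Juran, *A genuine equivariant recognition principle for finite groups*, arXiv:2508.04421.

[KMZ] H. J. Kong, J. P. May and F. Zou, *Orbital presheaves in equivariant infinite loop space theory*, arXiv:2607.12141.

[Le] T. Lenz, *G-global homotopy theory and algebraic K-theory*, arXiv:2012.12676.

[LMS] L. G. Lewis, J. P. May and M. Steinberger, *Equivariant Stable Homotopy Theory*, Lecture Notes in Math. 1213, Springer, 1986.

[LNP] S. Linskens, D. Nardin and L. Pol, *Global homotopy theory via partially lax limits*, arXiv:2206.01556.

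[MMO] J. P. May, M. Merling and A. M. Osorno, *Equivariant infinite loop space theory, the space level story*, arXiv:1704.03413.

[RS] C. Rourke and B. Sanderson, *Equivariant configuration spaces*, J. London Math. Soc. 62 (2000).

[Sc] S. Schwede, *Global Homotopy Theory*, Cambridge University Press, 2018.

[Se] G. Segal, *Categories and cohomology theories*, Topology 13 (1974).

[Sh] K. Shimakawa, *Infinite loop G-spaces associated to monoidal G-graded categories*, Publ. Res. Inst. Math. Sci. 25 (1989).

[SW] P. Salvatore and N. Wahl, *Framed discs operads and Batalin–Vilkovisky algebras*, Q. J. Math. 54 (2003).

[W] A. G. Wasserman, *Equivariant differential topology*, Topology 8 (1969).

[Z] F. Zou, *A geometric approach to equivariant factorization homology and nonabelian Poincaré duality*, arXiv:2008.08234.
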